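\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rth}{\R^3}
\newcommand{\esf}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assertion}[theorem]{Assertion}

\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip \labelsep}
{\hfill$\Box$\par\medskip}

\begin{document}
\title{A Picard Theorem for the Gauss map\\ of embedded $CMC$ surfaces in $\rth$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the value distribution of the Gauss map of a complete surface $M$ embedded in $\rth$ with nonzero constant mean curvature. We prove that if five values, not all on one great circle, are taken only finitely often, then $M$ has finite topology. We also show that if $M$ has positive genus, then its Gauss map omits at most four values, and omits none when the second fundamental form is bounded. Finally, when an open set is omitted, we prove that $M$ is a finitely punctured sphere, we bound its number of ends, and we show that the interior of the omitted set is a union of at most four convex domains.

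\vspace{.1cm}\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 53C42, 53C43
\end{abstract}

\section{Introduction.}

A classical problem about complete surfaces of constant mean curvature in $\rth$ is to determine which directions the normal can avoid. For minimal surfaces the Gauss map is meromorphic, and the answer resembles Picard's theorem. Following work of Osserman~\cite{os} and Xavier~\cite{xa}, Fujimoto~\cite{fu} proved that a complete nonflat minimal surface omits at most four directions. Mo and Osserman~\cite{mo} proved that if five directions are taken only finitely often, then the total curvature is finite.

For surfaces of nonzero constant mean curvature ($CMC$ surfaces), the Gauss map is only harmonic, and it can omit a great deal. The Gauss image of a Delaunay surface\footnote{By a Delaunay surface we mean a round cylinder or an unduloid.} is a band around a great circle, and this band can be arbitrarily thin. Hoffman, Osserman and Schoen~\cite{hos} proved that a complete $CMC$ surface with Gauss image in a closed hemisphere is a cylinder. A conjecture attributed to do Carmo asserts that the Gauss image always contains a great circle; Seaman~\cite{se} verified it for helicoidal surfaces. To our knowledge, no counterpart of the theorems of Osserman, Fujimoto or Mo--Osserman has been proved for $CMC$ surfaces, even for embedded ones.

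We obtain such counterparts for embedded surfaces. No assumption of properness, bounded curvature or conformal type is needed. Let $M\subset\rth$ be a complete, connected, embedded $CMC$ surface. In section~\ref{picard} we prove the following result, which we call the Picard Theorem:
\begin{quote}
{\it If $M$ has infinite topology, then its Gauss map takes every value infinitely often, outside a set which has at most four points or lies on a great circle.}
\end{quote}
In section~\ref{omit} we turn to values that are not taken at all, and prove:
\begin{quote}
{\it If $M$ has positive genus, then its Gauss map omits at most four values. If, in addition, $M$ has bounded second fundamental form, then its Gauss map is onto.}
\end{quote}
\begin{quote}
{\it The interior of the omitted set has at most four components, and each is convex. If it contains a disk of radius $\rho$, then $M$ has genus zero and at most $1+1/\sin^2\rho$ ends.}
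\end{quote}
In particular, only Delaunay surfaces omit a disk of radius greater than $\pi/4$. It also follows that do Carmo's conjecture holds for every embedded surface of positive genus. We do not prove that conjecture for all embedded surfaces; Corollary~\ref{carmo} describes the case that remains.

We use the structure theory of Meeks~\cite{me} and Korevaar, Kusner and Solomon~\cite{kks}, together with the results of Meeks and Tinaglia~\cite{mt} on translational limits and on the mean convex side of $M$. The picture of an embedded $CMC$ surface as a balanced network of Delaunay tubes is due, in the finite topology case, to Korevaar and Kusner~\cite{kk}. In our setting, translational limits show that $M$ consists of such tubes away from its umbilic points. If three independent directions are taken finitely often, the Gauss--Bonnet formula shows that almost all tubes leaving a large ball point into one convex cone. Their forces can only be balanced near umbilic points on the boundary of the ball. The number of umbilic points must then be finite or grow exponentially, and the second possibility contradicts cubical area growth.

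\section{Limit surfaces of an embedded $CMC$ surface.}\label{limits}

In this section we describe the limits of $M$ under translations. We scale so that the mean curvature is one, and we choose the Gauss map $\nu\colon M\to\esf^2$ so that the position vector satisfies $\Delta x=-2\nu$. The eigenvalues of $d\nu$ are $1\pm q$ with $q\geq0$, and ${\cal U}=\{q=0\}$ is the set of umbilic points. A compact embedded $CMC$ surface is a round sphere by Alexandrov's theorem, so we assume throughout that $M$ is noncompact. On a $CMC$ surface which is not a sphere, the umbilic points are isolated, and the principal line fields have index at most $-\frac12$ at each of them~\cite{ho}. In particular, umbilic points persist under smooth perturbations.

\begin{definition}{\rm A point $a\in\esf^2$ is an {\em exceptional value} if $\nu^{-1}(a)$ is finite, and an {\em omitted value} if $\nu^{-1}(a)$ is empty.}
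\end{definition}

\begin{lemma}\label{curv}
A complete $CMC$ surface with five exceptional values has bounded second fundamental form.
\end{lemma}

\begin{proof}
Otherwise there is an intrinsically divergent sequence $p_n$ with $|d\nu|(p_n)\to\infty$. For $n$ large, the intrinsic unit ball about $p_n$ omits the five values. Choose a point of this ball which maximizes the product of $|d\nu|$ and the distance to the boundary, and rescale so that $|d\nu|=1$ there. By the standard blow-up argument, a subsequence converges to a complete, nonflat, immersed minimal surface. Its Gauss map has nonzero local degree at every point, so it also omits the five values. This contradicts Fujimoto's theorem.
\end{proof}

The next theorem collects the known results that we use. For items~{\it 1} and~{\it 2}, see the Dynamics Theorem of~\cite{mt} and the remark following it, and also~\cite{mr}. Item~{\it 3} is proved in~\cite{me,kks}.

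\begin{theorem}\label{known}
Let $M$ be a complete, connected, noncompact, embedded $CMC$ surface with bounded second fundamental form.
\begin{enumerate}
\item $M$ is properly embedded, and its area in balls of radius $R\geq1$ is at most a constant times $R^3$. The closed domain $W$ on its mean convex side is a handlebody\footnote{That is, $W$ is homeomorphic to a regular neighborhood of a connected, properly embedded graph.}. Every point of $W$ is at distance less than one from $M$, and $M$ has a collar of fixed width in $W$.
\item For any sequence $p_n\in M$, a subsequence of the pointed domains $W-p_n$ converges smoothly to a complete flat three-manifold $W_\infty$ immersed in $\rth$, injectively on its interior. The boundary component $\Sigma$ containing the base point is a noncompact, properly immersed $CMC$ surface.
\item Every annular end of $M$ is smoothly asymptotic to a Delaunay surface. If $\Sigma$ as in item~2 has finite topology, then it has at least two ends, and if it has exactly two, then it is a Delaunay surface.
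\end{enumerate}
\end{theorem}

We call the surfaces $\Sigma$ in item~{\it 2} the {\em limit surfaces} of $M$. They include translates of $M$. Because of the collar, compact domains of $\Sigma$ are limits of diffeomorphic domains in $M-p_n$. By a diagonal argument, a pointed limit of limit surfaces is a limit surface. For the rest of this section, $M$ is as in Theorem~\ref{known}.

\begin{lemma}\label{del}
Let $\Sigma$ be a limit surface of $M$.
\begin{enumerate}
\item If $\Sigma$ has no umbilic points, then it is a Delaunay surface.
\item If some fiber of the Gauss map of $\Sigma$ is not discrete, then $\Sigma$ is a cylinder.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\Sigma$ has no umbilic points. Then $\inf_\Sigma q>0$, since otherwise a limit of translates of $\Sigma$ would have an umbilic point, and so would $\Sigma$. The Hopf differential is holomorphic, so $q\,ds^2$ is a complete flat metric on $\Sigma$. Hence $\Sigma$ is homeomorphic to a plane or an annulus, and item~{\it 1} follows from item~{\it 3} of Theorem~\ref{known}.

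We now prove item~{\it 2}. By analyticity, $\nu$ is constant along some arc $c\subset\Sigma$. Then $c$ is a line of curvature with principal curvature zero, so $q=1$ on $c$. Away from the umbilic points write $q=e^{-2\omega}$. In the flat metric $q\,ds^2$, the lines of curvature are straight and the Gauss equation is
\[
\Delta\omega+2\sinh 2\omega=0 .
\]
Since $\omega=0$ on the segment $c$, uniqueness for the analytic Cauchy problem shows that $\omega$ is locally odd under reflection in $c$.

Take the largest Euclidean disk which immerses isometrically into the nonumbilic part of $(\Sigma,q\,ds^2)$ with center at a given point of $c$. On this disk $\omega$ is odd, by analyticity. It is bounded from below, because $q$ is bounded. Therefore it is bounded. If the disk had finite radius, its image would lie in a compact set free of umbilic points, and the disk could be enlarged. So the whole plane immerses, and the immersion is a covering of the nonumbilic part of $\Sigma$. Thus $q$ is bounded away from zero there, and $\Sigma$ has no umbilic points. By item~{\it 1}, $\Sigma$ is a Delaunay surface. The Gauss map of a noncylindrical Delaunay surface has discrete fibers, so $\Sigma$ is a cylinder.
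\end{proof}

Let $d_M$ and $d_W$ denote the intrinsic distances in $M$ and $W$. The proof of the next lemma is a limit version of Frankel's argument~\cite{fr}.

\begin{lemma}\label{chord}
For every $r>0$ there exists $R(r)$ such that $p,p'\in M$ and $d_W(p,p')\leq r$ imply $d_M(p,p')\leq R(r)$.
\end{lemma}

\begin{proof}
Otherwise some connected limit $W_\infty$ has more than one boundary component. Let $d$ be the infimum of the lengths of paths joining distinct components. The collar gives $d>0$. Choose such paths with lengths tending to $d$. Their midpoints are at distance $\frac d2+o(1)$ from $\partial W_\infty$, since a substantially closer boundary point would give a shorter path. After translating and passing to a limit, we obtain two $CMC$ disks joined by a segment of length $d$ which locally minimizes the distance between them. Their mean curvature vectors point toward each other. Write the disks as graphs $f_-<f_+$ over a plane orthogonal to the segment. At the segment, $f_+-f_-$ has a local minimum, while $\Delta f_+=-2$ and $\Delta f_-=2$. This is impossible.
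\end{proof}

One consequence will be used repeatedly: a sufficiently long part of $M$ which is close to a Delaunay surface encloses, away from its boundary, a solid tube contained in $W$.

We also recall the force of~\cite{kks}. Let $\gamma$ be a boundary curve of a domain in $M$, with outward conormal $\eta$. Its {\em force} is
\[
F(\gamma)=\int_\gamma\eta-2\int_S n,
\]
where $S$ spans $\gamma$ and the normal $n$ points to the same side as $\eta$. The force depends only on the homology class of $\gamma$. For a parallel circle of a Delaunay surface with neck radius $r\in(0,\frac12]$ and outward unit axis direction $v$, it equals $wv$ with $w=2\pi r(1-r)$. If $y$ is the distance to the axis and $\psi$ is the slope angle of the meridian, conservation of force reads $y\cos\psi-y^2=r(1-r)$. Hence the minimum of $\cos\psi$ is $2\sqrt{r(1-r)}$. So the Gauss image is the closed band complementary to two open disks about $\pm v$, whose radius $\alpha\in(0,\frac\pi2]$ satisfies
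\begin{equation}\label{weight}
w=\frac\pi2\sin^2\alpha .
\end{equation}

\section{The Picard Theorem.}\label{picard}

We now state our main result.

\begin{theorem}[Picard Theorem]\label{P}
Let $M\subset\rth$ be a complete, connected, embedded $CMC$ surface. Then $M$ is properly embedded and has finite topology in each of the following cases.
\begin{enumerate}
\item $M$ has five exceptional values which do not all lie on one great circle.
\item $M$ has bounded second fundamental form and three linearly independent exceptional values.
\end{enumerate}
\end{theorem}

\begin{corollary}
The Gauss map of a complete, connected, embedded $CMC$ surface of infinite topology takes almost every value infinitely often.
\end{corollary}

We know of no surface of infinite topology with five exceptional values on a great circle, and we expect that there is none.

\begin{conjecture}
A complete, connected, embedded $CMC$ surface of infinite topology has at most four exceptional values.
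\end{conjecture}

\noindent{\it Proof of Theorem~\ref{P}.} By Lemma~\ref{curv}, it suffices to treat case~{\it 2}. Let $a_1,a_2,a_3$ be the three values. Fix a large number $\Lambda$, depending only on $M$, and then a small $\ve>0$. The conditions on both appear below. Positive constants denoted by $c_0,C_0$ are independent of $\ve$, while those denoted by $c,C$ may depend on $\ve$. All are independent of the radius $r$ used below, and their values may change from line to line.

We first construct an exhaustion of $M$. Call $p\in M$ {\em regular} if a neighborhood of $p$ is a normal graph, of $C^4$ norm less than $\ve$, over a piece of axial length $20\Lambda$ of a Delaunay limit surface, with $p$ at its middle. A {\em neck} is a curve in the middle half of such a graph which lies over a parallel circle of least radius. The curvature bound gives a positive lower bound for these radii. By Lemma~\ref{del} and compactness, there is an $R_0$ such that every point at intrinsic distance at least $R_0$ from ${\cal U}$ is regular.

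Choose a maximal family of necks at mutual intrinsic distance at least $\Lambda$. A {\em link} is the closed annulus between two consecutive necks of this family in one of the graphs. Every point at distance at least $R_0+10\Lambda$ from ${\cal U}$ lies in a link, and every neck of the family that far from ${\cal U}$ bounds two links.

Fix $\delta>0$, small relative to the injectivity radius and the curvature bound. For each $p\in M$ there is a closed geodesic disk centered at $p$, with radius in $[\delta,2\delta]$, on whose boundary
\begin{equation}\label{avoid}
q\geq c,\qquad\mbox{and}\qquad \min_i|\nu-a_i|\geq c\ \mbox{ if } d_M(p,{\cal U})\leq R_0+20\Lambda .
\end{equation}
Indeed, umbilic points are isolated on every limit surface. A limit surface based within bounded distance of ${\cal U}$ is not a cylinder, so its Gauss map has discrete fibers by Lemma~\ref{del}. Compactness gives the uniform constant $c$. Keep the disks whose centers form a maximal $\delta$-separated set. They cover $M$. After slightly increasing the radii, their boundary circles and the chosen necks are in general position. Since $\delta$ is small, each of these curves has a bounded number of intersection points with the others.

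Let $B(r)$ be the intrinsic ball of radius $r$ about a fixed point of $M$. Let $D(r)$ be the union of the chosen disks which meet $B(r)$ and of the links which meet one of those disks. Then $D(r)$ is a compact connected surface and
\[
B(r)\subset D(r)\subset B(r+C).
\]
Call a component of $\partial D(r)$ {\em regular} if it is a neck bounding two links, one contained in $D(r)$ and the other with interior disjoint from $D(r)$. Call the other components {\em singular}. By construction, every singular component lies within distance $R_0+11\Lambda$ of ${\cal U}$.

Let $n=n(r)$ be the number of regular components and let $g=g(r)$ be the genus of $D(r)$. Let $U(r)$ be the number of umbilic points in $B(r)$. For a sufficiently large constant $L$, put
\[
u=u(r)=U(r+L)-U(r-L).
\]
Then the singular part of $\partial D(r)$ consists of at most $Cu$ arcs, each lying on a neck or on a circle that satisfies both inequalities in \eqref{avoid}. From now on, $r$ is so large that $B(r-L)$ contains all the preimages of $a_1,a_2,a_3$.

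Let $\gamma$ be a regular component, and let $v(\gamma)$ be the unit direction of its approximating Delaunay axis that points out of $D(r)$. The Gauss map takes $\gamma$ diffeomorphically to a curve which is $C_0\ve$-close in $C^2$ to the great circle orthogonal to $v(\gamma)$. Say that $\gamma$ is {\em $a_i$-ascending} if $a_i$ and $v(\gamma)$ lie on the same side of $\nu(\gamma)$, and let $n_i$ be the number of such components.

\begin{assertion}\label{GB}
For $i=1,2,3$,
\[
n_i+g\leq C_0\ve n+C(1+u),\qquad -\chi(D(r))\leq C(1+n+u).
\]
\end{assertion}

\begin{proof}
Let $(\vartheta,\phi)$ be polar coordinates about $a_i$. The form $\beta=-(1+\cos\vartheta)\,d\phi$ is a smooth primitive of the area form on $\esf^2-\{a_i\}$. Let $d_i$ be the sum of the local degrees of $\nu$ at the finitely many preimages of $a_i$. The theorems of Stokes and Gauss--Bonnet give
\begin{equation}\label{gb}
2\pi\chi(D(r))=4\pi d_i+\int_{\partial D(r)}\nu^*\beta+\int_{\partial D(r)}\kappa_g+\sum(\mbox{exterior angles}).
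\end{equation}
A regular component has total geodesic curvature at most $C_0\ve$ in absolute value. The integral of $\nu^*\beta$ over it is the signed area of the side of its Gauss image which does not contain $a_i$. Up to an error $C_0\ve$, this is $2\pi$ if the component is $a_i$-ascending and $-2\pi$ otherwise.

Each singular arc contributes a bounded amount to \eqref{gb}. For arcs of circles this follows from \eqref{avoid}. For arcs of necks, note that $\beta+2\,d\phi$ is smooth near $a_i$, and that a curve $C^1$-close to an arc of a great circle subtends a bounded net angle at any point off it. Hence
\[
\big|\chi(D(r))-(2n_i-n)\big|\leq C_0\ve n+C(1+u).
\]
This gives the second inequality. Since $D(r)$ is connected, $\chi(D(r))\leq2-2g-n$, which gives the first.
\end{proof}

\begin{assertion}\label{force}
The sum of the forces of the regular components of $\partial D(r)$ has norm at most $Cu$.
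\end{assertion}

\begin{proof}
Let $W_1$ be the set of $x\in W$ such that every point of $M$ within $d_W$-distance two of $x$ lies in $D(r)$. Let $W_0$ be the set of $x\in W$ such that no such point lies in $D(r)$. Every point of $W$ is within distance one of $M$, so $d_W(W_0,W_1)\geq1$. The function $\varphi=\max\{0,1-d_W(\cdot,W_1)\}$ is $1$-Lipschitz, has compact support, and equals $j$ on $W_j$. By Lemma~\ref{chord}, the complement of $W_0\cup W_1$ lies within $d_W$-distance $R_1=2+R(4)$ of $\partial D(r)$. From $\Delta x=-2\nu$ and the divergence theorem,
\begin{equation}\label{bal}
\int_M\nabla^M\varphi-2\int_W\nabla\varphi=0 .
\end{equation}

We choose $\Lambda$ large compared with $R_1$ and $R(4R_1)$. Then the $R_1$-neighborhood in $W$ of a regular component $\gamma$ lies in a solid tube, and it is disjoint from the corresponding neighborhood of the rest of $\partial D(r)$. Across it, $\varphi$ passes from one to zero. The same integration by parts, applied in this tube, shows that it contributes exactly $-F(\gamma)$ to \eqref{bal}. The remaining contribution comes from the $R_1$-neighborhoods of at most $Cu$ arcs of bounded length. By the area bound in Theorem~\ref{known}, it has norm at most $Cu$.
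\end{proof}

We now combine the two assertions. Put $b=a_1+a_2+a_3$. If a regular component $\gamma$ is not $a_i$-ascending for any $i$, then $\ip{a_i}{v(\gamma)}\leq C_0\ve$ for $i=1,2,3$. By linear independence, $\sum_i|\ip{a_i}{v}|\geq c_0$ for every unit vector $v$. So, for $\ve$ small, $\ip{b}{v(\gamma)}\leq-c_0$. The force $F(\gamma)$ is within $C_0\ve$ of $wv(\gamma)$ for some $w\in[c_0,\frac\pi2]$, and therefore $\ip{b}{F(\gamma)}\leq-c_0$. Assertions~\ref{force} and~\ref{GB} now give
\[
c_0n\leq C_0(n_1+n_2+n_3)+Cu\leq C_0\ve n+C(1+u).
\]
Fixing $\ve$ sufficiently small, we conclude that
\begin{equation}\label{ng}
n+g\leq C(1+u),\qquad -\chi(D(r))\leq C(1+u).
\end{equation}

Next apply the Poincar\'e--Hopf formula to the line field of maximal principal curvature on $D(r)$. This field is almost tangent to every neck. By \eqref{avoid}, it turns by a bounded angle along each singular arc. Every umbilic point has index at most $-\frac12$, so $U(r)\leq-2\chi(D(r))+Cu$. Together with \eqref{ng}, this gives
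\[
U(r)\leq C\big(1+U(r+L)-U(r-L)\big)\qquad\mbox{for all large } r .
\]
If ${\cal U}$ were infinite, we would have $U(r+L)\geq(1+c)\,U(r-L)$ for all large $r$, and $U$ would grow exponentially. On the other hand, \eqref{avoid} and the Poincar\'e--Hopf formula bound the number of umbilic points in each chosen disk. Thus $U(r)\leq C\,{\rm Area}(B(r+1))\leq Cr^3$. Therefore ${\cal U}$ is finite.

It follows that $u(r)=0$ for large $r$, so that $\partial D(r)$ has no singular components. By \eqref{ng}, the domains $D(r)$ have bounded genus and a bounded number of boundary curves. Since they exhaust $M$, the surface has finite topology.\hfill$\Box$

\section{Embedded $CMC$ surfaces whose Gauss map omits a value.}\label{omit}

In this section we show that omitted values restrict the topology much further.

\begin{theorem}\label{O}
Let $M\subset\rth$ be a complete, connected, embedded $CMC$ surface, and let $E$ be its set of omitted values.
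\begin{enumerate}
\item If $M$ has positive genus, then $E$ has at most four points. If, in addition, $M$ has bounded second fundamental form, then $E$ is empty.
\item If $E$ has nonempty interior, then $M$ is properly embedded, has genus zero and has a finite number $k$ of ends. The interior of $E$ has at most four components, and each is convex.
\item If $E$ contains an open disk of radius $\rho$, then $\rho\leq\frac\pi2$ and $(k-1)\sin^2\rho\leq1$. In particular, if $\rho>\frac\pi4$, then $M$ is a Delaunay surface.
\end{enumerate}
\end{theorem}

The following corollary is proved after the theorem.

\begin{corollary}\label{carmo}
Suppose the Gauss image of a complete, connected, embedded $CMC$ surface $M$ does not contain a neighborhood of any great circle. Then $M$ is properly embedded, has bounded second fundamental form and genus zero, and every Delaunay surface among its limit surfaces is a cylinder.
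\end{corollary}

\noindent{\it Proof of Theorem~\ref{O}.} We first prove item~{\it 1}. By Lemma~\ref{curv}, it suffices to show that $M$ has genus zero if it has bounded second fundamental form and omits a value $a$. We do this by pushing the loops of $W$ in the direction $a$.

Let $h(x)=\ip{x}{a}$. Choose $\delta_0$ small compared with the width of the collar and the radii of curvature of $M$. For $x\in W$, let $d(x)$ be the distance to $M$ and put $\zeta=\max\{0,1-d/\delta_0\}$. Extend $\nu$ to the collar so that it is constant along normal segments. The vector field $Z=a-\zeta\nu$ is bounded and Lipschitz on $W$. Since $\nu\neq a$, it points strictly into $W$ along $M$, and
\begin{equation}\label{Z}
\ip{Z}{a}=1-\zeta+\tfrac12\zeta|\nu-a|^2>0,\qquad |Z|^2\leq2\ip{Z}{a}.
\end{equation}
So its flow $\Phi_t\colon W\to W$ exists for all $t\geq0$, and $h$ increases along trajectories.

\begin{assertion}\label{trap}
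If $h$ is bounded along a trajectory, then the trajectory enters a relatively open, forward invariant subset of $W$ on which $h$ is bounded and which is contained in a contractible subset of $W$.
\end{assertion}

\begin{proof}
By \eqref{Z}, $|Z|^2$ is integrable along the trajectory, and so $Z\to0$. Since $Z$ has no zeros, the trajectory diverges. It also approaches $M$, and $\nu\to a$ along its projection to $M$. On any limit surface based at points diverging along this projection, the fiber of the Gauss map over $a$ is not discrete. By Lemma~\ref{del}, every such limit is a cylinder with axis orthogonal to $a$. So a tail of the projection is covered by overlapping, almost cylindrical annuli, and it lies in an annular end of $M$. This end is asymptotic to a cylinder with outward direction $v\perp a$.

The end bounds a solid tube $T\subset W$. For $s\geq s_0$, the sections $T\cap\{\ip{x}{v}=s\}$ are uniformly convex disks, and we let $T$ be their union. Let $m(s)$ be the maximum of $h$ on the section at $s$. The function $m$ is smooth and has a finite limit $m_\infty$. Its derivative never vanishes, because $m'(s)=0$ would give $\nu=a$ at the highest point of the section.

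Let $x$ be a point on the tail of the trajectory and let $p\in M$ be its nearest point. Uniform convexity of the sections gives $m(\ip pv)-h(p)\leq C|\nu(p)-a|^2$. Hence, by \eqref{Z},
\[
0\leq m(\ip xv)-h(x)\leq C\big(d(x)+|\nu(p)-a|^2\big)\leq C\ip{Z}{a}.
\]
In particular, $h\to m_\infty$ along the trajectory. Suppose $m$ is decreasing. Then $y(t)=m_\infty-h$ satisfies $0<y\leq-Cy'$, so it decays exponentially. By \eqref{Z}, the length of the trajectory over $[j,j+1]$ is at most $\sqrt{2y(j)}$. The trajectory then has finite length, which contradicts its divergence.

Thus $m$ is increasing. The set $\{x\in T\mid h(x)>m(s_0)\}$ has the required properties.
\end{proof}

Suppose first that $h$ is bounded along some trajectory. Let $O$ be the set given by Assertion~\ref{trap}, and let $\widehat O$ be the open set of points whose trajectories enter $O$. Along the trajectory of a point $x$ in the closure of $\widehat O$, we have $h\leq\sup_Oh$. So this trajectory enters a set $O'$ as in the assertion, and so do all nearby trajectories. Some of these also enter $O$. A trajectory of bounded height diverges in a single annular end, so $O$ and $O'$ belong to the same end. Since $h\to m_\infty$ along the trajectory of $x$, we get $x\in\widehat O$. Thus $\widehat O$ is open and closed, and $\widehat O=W$. By compactness, the flow carries every loop into $O$. Hence $W$ is simply connected, and since $W$ is a handlebody, $M$ has genus zero.

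Suppose now that $h\to\infty$ along every trajectory. If $M$ had positive genus, the handlebody $W$ would contain a compact, properly embedded disk $S$ and a loop $\gamma$ with intersection number one with $S$. By Dini's theorem, $h\to\infty$ uniformly on $\Phi_t(\gamma)$. So $\Phi_t(\gamma)$ is disjoint from $S$ for large $t$. This contradiction completes the proof of item~{\it 1}.

We next prove item~{\it 2}. Its first statement follows from item~{\it 1} and Theorem~\ref{P}. Let $v_1,\ldots,v_k$ be the outward directions of the Delaunay ends of $M$ and let $w_jv_j$ be their forces. Then
\begin{equation}\label{sum}
\sum_{j=1}^kw_jv_j=0,\qquad 0<w_j\leq\tfrac\pi2 .
\end{equation}
Let $A_j$ be the closed band which is the Gauss image of the $j$-th asymptotic Delaunay surface. It lies in the closure of $\nu(M)$, so it is disjoint from the interior $E^\circ$ of $E$.

Take $a\in E^\circ$, and let $k^+$ be the number of ends with $\ip{a}{v_j}>0$. Apply \eqref{gb} to $a$ and to the domain obtained by cutting $M$ along one distant neck in each end. In the limit we get $2-k=k^+-(k-k^+)$, so $k^+=1$. Therefore $E^\circ$ is contained in the union of the disjoint, open, convex sets
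\[
V_j=\{a\in\esf^2\mid\ip{a}{v_j}>0,\ \ip{a}{v_l}<0\mbox{ for all }l\neq j\}.
\]

At most four of the sets $V_j$ are nonempty. Otherwise, choose points $a_j\in V_j$ for five indices. Five vectors in $\rth$ satisfy a nontrivial linear relation whose coefficients sum to zero. So there are disjoint nonempty sets $I,J$ of these indices and positive numbers $t_j$ with
\[
z=\sum_{j\in I}t_ja_j=\sum_{j\in J}t_ja_j .
\]
The first expression gives $\ip{z}{v_l}<0$ for $l\notin I$, and the second gives the same for $l\notin J$. Hence $\ip{z}{v_l}<0$ for every $l$, contrary to \eqref{sum}. Item~{\it 2} now follows from the next assertion.

\begin{assertion}
Each set $E^\circ\cap V_j$ is convex.
\end{assertion}

\begin{proof}
Let $a,b\in E^\circ\cap V_j$ be distinct, and let $\sigma$ be the shorter arc joining them. It suffices to show that $\sigma\subset E$, since the same then holds for all nearby endpoints. For every $l$, the points $a,b$ lie in the same convex component of $\esf^2-A_l$. So $\sigma$ misses every band, and $K=\nu^{-1}(\sigma)$ is compact. Suppose $K$ is nonempty.

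Choose a unit vector $e$ orthogonal to $a$ and $b$, and put $f_1=\ip{\nu}{e}$ and $f_2=\ip{\nu}{a+b}$. Since $a$ and $b$ are omitted, $K$ is open and closed in $\{f_1=0\}$. Hence $K$ has a compact neighborhood $N$ such that $f_2>0$ on $N$ and $f_1\neq0$ on $\partial N$. The analytic function $f_1/f_2$ is not constant near any point of $K$, because $M$ is connected and noncompact. By Sard's theorem, for some value close to zero it has a nonempty regular level set $\Gamma\subset N$, which consists of closed curves. Orient $\Gamma$ so that $*d(f_1/f_2)$ is positive along it. Then
\[
\int_\Gamma\big(f_2*df_1-f_1*df_2\big)=\int_\Gamma f_2^2*d(f_1/f_2)>0 .
\]
The form on the left is a constant linear combination of the components of $\nu\times*d\nu$. Since $d\nu$ is symmetric with trace two, $\nu\times*d\nu=2\,dx-d\nu$, which is exact. This is a contradiction.
\end{proof}

Finally, we prove item~{\it 3}. Let $a$ be the center of the disk, and number the ends so that $a\in V_1$. For $j\neq1$, the disk lies in the component of $\esf^2-A_j$ centered at $-v_j$. If $\alpha_j$ is the radius of this component, then $\rho\leq\alpha_j\leq\frac\pi2$, and the angle between $a$ and $-v_j$ is at most $\alpha_j-\rho$. By \eqref{weight},
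\[
-w_j\ip{a}{v_j}\geq\frac\pi2\sin^2\alpha_j\cos(\alpha_j-\rho)\geq\frac\pi2\sin^2\rho .
\]
The last step holds because $\sin^2\alpha\cos(\alpha-\rho)$ is log-concave on $[\rho,\frac\pi2]$, with values $\sin^2\rho$ and $\sin\rho$ at the endpoints. Summing over $j\neq1$ and using \eqref{sum}, we obtain
\[
(k-1)\frac\pi2\sin^2\rho\leq w_1\ip{a}{v_1}\leq\frac\pi2 .
\]
If $\rho>\frac\pi4$, then $k=2$, and $M$ is a Delaunay surface by Theorem~\ref{known}.\hfill$\Box$

\vspace{.3cm}\noindent{\it Proof of Corollary~\ref{carmo}.} The complement of a finite set contains a neighborhood of a great circle, so $M$ omits infinitely many values. Lemma~\ref{curv}, Theorem~\ref{known} and Theorem~\ref{O} give every conclusion but the last. On a noncylindrical Delaunay surface, the Gauss map takes a neighborhood of a neck diffeomorphically onto a neighborhood of a great circle. This property is stable under smooth perturbations, so no such surface is a limit surface of $M$.\hfill$\Box$

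\begin{remark}{\rm For Delaunay surfaces the interior of the omitted set has two components, and the cylinder gives equality in item~{\it 3} of Theorem~\ref{O}. We do not know whether four components can occur. We also do not know whether any surface other than the cylinder satisfies the hypothesis of Corollary~\ref{carmo}. If none does, then do Carmo's conjecture holds for all embedded surfaces.}
\end{remark}

\end{document}
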